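\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mc}{\mathcal}
\newcommand{\fing}{\mathfrak{g}}
\newcommand{\ra}{\rightarrow}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\eu}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Supp}{Supp}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem*{MainTh}{Main Theorem}
\newtheorem{Pro}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Co}[Th]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Th]{Remark}

\title{Quasi-lisse vertex algebras and symplectic singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

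\begin{abstract}
We consider non-negatively graded affine Poisson varieties whose bracket
has negative degree. We prove that such a variety has finitely many
symplectic leaves if and only if its normalization has symplectic
singularities in the sense of Beauville. This is a converse to Kaledin's
finiteness theorem. In particular a vertex algebra is quasi-lisse if and
only if the normalization of its associated variety has symplectic
singularities. We deduce that all the symplectic leaves then have finite
fundamental groups, and that only finitely many normalizations occur for
quasi-lisse vertex algebras with strong generators of given weights.
\end{abstract}

\maketitle

\section{Introduction}

Let $V=\bigoplus_{\Delta\in\frac1r\Z_{\geq0}}V_\Delta$ be a finitely
strongly generated graded vertex algebra with $V_0=\C$, $R_V$ its
$C_2$-algebra \cite{Zhu}, and $X_V=\Spec (R_V)_{\red}$ its associated
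variety \cite{A1}. One says that $V$ is {\em quasi-lisse} \cite{AK} if the
Poisson variety $X_V$ has finitely many symplectic leaves. In this article
we determine what kind of singularities $X_V$ can then have.

The basic examples are the admissible affine vertex algebras
$L(k\Lambda_0)$ attached to a simple Lie algebra $\fing$. Arakawa
\cite{A3} classified their simple modules in the category $\mc{O}$, and
with them the primitive ideals of Zhu's algebra $U(\fing)/I_k$. He also
showed that $X_{L(k\Lambda_0)}$ and the zero set of $\gr I_k$ are one and
the same nilpotent orbit closure \cite{A2,A4}. By a theorem of Hinich and
Panyushev \cite{Hin,Pan}, the normalization of this variety has symplectic
singularities. Recall that a normal Poisson variety has {\em symplectic
singularities} \cite{Bea} if its bracket is given on the smooth locus by a
symplectic form, and this form extends to a regular $2$-form on a
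resolution. The conjectural identification of associated varieties with
Higgs branches \cite{BR,A5} suggests the same property for every
quasi-lisse vertex algebra, although in general the leaves are not orbits
and no resolution is at hand.

We prove this as a statement of Poisson geometry. By a {\em graded Poisson
variety} we mean $X=\Spec A$, where $A$ is a reduced, finitely generated
Poisson algebra over $\C$ such that
\begin{align}\label{eq:graded}
A=\bigoplus_{i\in\Z_{\geq0}}A_i,\quad A_iA_j\subset A_{i+j},\quad
\{A_i,A_j\}\subset A_{i+j-l}
\end{align}
for some integer $l>0$. It may be reducible, and $A_0$ may be larger than
$\C$.

\begin{MainTh}
A graded Poisson variety has finitely many symplectic leaves if and only
if its normalization has symplectic singularities. In particular $V$ is
quasi-lisse if and only if the normalization of $X_V$ has symplectic
singularities.
\end{MainTh}

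Here $V$ need not be simple or conformal, and it may be a vertex
superalgebra.

The ``if'' part is essentially Kaledin's theorem \cite{Ka1}; the new
assertion is the ``only if'' part. Symplectic singularities have mostly
been established one family at a time: for normalized nilpotent orbit
closures \cite{Hin,Pan}; for finite quotients \cite{Bea}; for quiver
varieties by Bellamy and Schedler \cite{BS}; for the reductions attached
to $3$-large representations by Herbig, Schwarz and Seaton \cite{HSS}; for
Coulomb branches by Bellamy \cite{Bel}. The first of these results covers
the quasi-lisse affine vertex algebras and their Drinfeld--Sokolov
reductions, for which see \cite{AM,ADS}. Each of these proofs depends on a
construction of the variety. The closest general results are Flenner's
extension theorem \cite{Fl2}, which applies when the singular locus has
codimension at least four, and the criterion of Flenner and Watanabe
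\cite{Fl1,Wat}, which treats the vertex of a Cohen--Macaulay cone whose
other singularities are known to be rational; see also Namikawa
\cite[\S2]{N2}. We make no assumption on the singularities. For the
opposite problem of finding a grading on a given symplectic singularity we
refer to \cite{NO,XZG}.

Main Theorem applies to the closure of each leaf. Together with known
results on symplectic singularities it shows that several properties of
admissible affine vertex algebras hold in general.

\begin{Th}\label{Th:VA}
Let $V$ be quasi-lisse, $S$ the closure of a $2n$-dimensional symplectic
leaf of $X_V$, and $\bar S$ its normalization.
\begin{enumerate}
\item $\bar S$ is Gorenstein with rational singularities. The Hilbert
series of $\C[\bar S]$ for the grading induced from $V$ satisfies
$H(q^{-1})=q^nH(q)$.
\item The leaf has a finite fundamental group.
\item Fix $r$, $n$ and $N$. As $V$ runs through the quasi-lisse vertex
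algebras strongly generated in weights at most $N$, the varieties $\bar S$
fall into finitely many isomorphism classes.
\item Suppose that $V$ is $\Z$-graded and purely even, and let $I$ be a
proper two-sided ideal of Zhu's algebra of $V$. Then the normalization of
the zero set of $\gr I$ has symplectic singularities.
\end{enumerate}
\end{Th}

In particular, once the number and the weights of the strong generators
are fixed, finitely many varieties account for the normalizations of all
the leaf closures. For affine vertex algebras these come from the
nilpotent orbits.

The difficulty in Main Theorem is that it has no local proof. Near a point
that is not fixed by $\C^*$, the grading only provides a vector field
rescaling the symplectic form, and such a vector field exists on some very
singular varieties with finitely many leaves (Remark \ref{Rem:sharp}). We
argue by induction on the dimension. Let $X$ be irreducible of dimension
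$2n$, and suppose that its normalization is not log canonical. We take the
log canonical modification of Odaka and Xu \cite{OX}. An exceptional
divisor is fibered over the closure of a leaf of dimension $2m<2n$. The
fibers are of log general type, and Hamiltonian flows identify them with
each other. With the induction hypothesis this yields a $j$-canonical form
of weight $jml$ on the divisor (Proposition \ref{Pro:form}). On the other
hand all $j$-canonical forms on $X$ have weight at least $jnl$, and
ampleness transfers this bound to the divisor. Hence the normalization is
log canonical (Proposition \ref{Pro:lc}). A residue argument then excludes
simple poles (Proposition \ref{Pro:canonical}). Log canonical
modifications were used in a similar spirit by Broustet and H\"oring
\cite{BH} for varieties with an endomorphism, and Hodge theory on the
fibers of a resolution is used in \cite{Ka1,N1}.

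In \S\ref{sec:leaves} we collect the facts on symplectic leaves that we
need and obtain the ``if'' part. In \S\ref{sec:lc} we prepare the
birational geometry. The ``only if'' part is proved in
\S\ref{sec:proof}, and Theorem \ref{Th:VA} in \S\ref{sec:VA}. In the
appendix we extend the result to filtered Poisson algebras, and thereby to
a class of vertex algebras that are not quasi-lisse.

\section{Associated varieties and symplectic leaves}\label{sec:leaves}

Varieties are reduced schemes of finite type over $\C$. We write
$X^{\reg}$ for the smooth locus of $X$ and $\bar X$ for its normalization,
which is the disjoint union of the normalizations of the irreducible
components.

Let $V$ be as in Introduction. Then $R_V=V/C_2(V)$, where $C_2(V)$ is
spanned by the vectors $a_{(-2)}b$, and
\begin{align*}
\bar a\,\bar b=\overline{a_{(-1)}b},\quad
\{\bar a,\bar b\}=\overline{a_{(0)}b}.
\end{align*}
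If $a$ and $b$ have weights $\Delta$ and $\Delta'$, then $a_{(i)}b$ has
weight $\Delta+\Delta'-i-1$. After multiplying all weights by $r$, we see
that $X_V$ is a graded Poisson variety with $l=r$. For a vertex
superalgebra one replaces $R_V$ by its even part \cite{Li}. Thus the
second assertion of Main Theorem is a special case of the first.

Let $X$ be an affine Poisson variety, and put $\xi_a=\{a,\cdot\}$ for
$a\in\C[X]$. The symplectic leaves are the equivalence classes for the
local flows of the vector fields $\xi_a$. The leaf through $x$ is a
connected immersed complex manifold whose dimension is the rank of the
bracket at $x$. A {\em Poisson subvariety} is a closed subvariety whose
ideal is stable under all $\xi_a$; it is a union of leaves. The
irreducible components, the singular locus, and the loci where the rank is
at most a given number are Poisson subvarieties. See \cite[\S3]{BG} for
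these facts. The bracket extends uniquely to $\bar X$ \cite{Ka2}.

We call an irreducible Poisson variety {\em nondegenerate} if the rank at
a general point equals its dimension. The next lemma is well known
\cite{BG,Ka1}.

\begin{Lem}\label{Lem:leaves}
An affine Poisson variety $X$ has finitely many leaves if and only if all
its irreducible Poisson subvarieties $S$ are nondegenerate. In this case
$S\mapsto S^{\reg}$ is a bijection from these subvarieties onto the
leaves, and $S\setminus S^{\reg}$ has codimension at least two in $S$.
\end{Lem}
\begin{proof}
If $S$ is a finite union of leaves, one of them has dimension $\dim S$, so
$S$ is nondegenerate.

Conversely, suppose that every $S$ is nondegenerate. Then every $S$ has
even dimension. Hence a proper Poisson subvariety of $S$ has codimension
at least two. This applies to the singular locus and to the locus where
the rank is less than $\dim S$. On $S^{\reg}$ the latter is the zero set
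of the top exterior power of the Poisson bivector, a section of a line
bundle, so it is empty. Thus $S^{\reg}$ is a connected symplectic manifold
preserved by the flows, that is, a leaf. Passing repeatedly to irreducible
components and singular loci, we cover $X$ by finitely many such leaves.
\end{proof}

\begin{Lem}\label{Lem:finite}
Let $X'\ra X$ be a finite surjective morphism of affine Poisson varieties.
Then $X'$ has finitely many leaves if and only if $X$ does.
\end{Lem}
\begin{proof}
We use Lemma \ref{Lem:leaves}. Suppose that $X$ has finitely many leaves.
An irreducible Poisson subvariety of $X'$ is generically \'etale over its
image, which is a Poisson subvariety of $X$. Hence it is nondegenerate.

Suppose that $X'$ has finitely many leaves, and let $S\subset X$ be an
irreducible Poisson subvariety. Choose a component $Z$ of its preimage
that maps onto $S$. The vector fields $\xi_a$ with $a\in\C[X]$ are tangent
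to $Z$. Let $L$ be the leaf of $X'$ containing a dense open subset of $Z$,
let $z\in Z$ be general, and let $W\subset T_z^*L$ be spanned by the
differentials $da$ with $a\in\C[X]$. The restriction $W\ra T_z^*Z$ is
surjective, because $Z\ra S$ is \'etale at $z$. The map $da\mapsto\xi_a(z)$
is an injection $W\ra T_zZ$, because $L$ is symplectic. So both maps are
bijective, and the form $(da,db)\mapsto\{a,b\}(z)=db(\xi_a(z))$ on $W$ has
rank $\dim Z=\dim S$.
\end{proof}

\begin{proof}[Proof of the ``if'' part of Main Theorem]
A variety with symplectic singularities has finitely many leaves by
\cite[Theorem 2.3]{Ka1}. Apply Lemma \ref{Lem:finite} to $\bar X\ra X$.
\end{proof}

Now let $X$ be a graded Poisson variety with finitely many leaves. The
grading defines an action of $\C^*$. Let $\eu$ be the Euler vector field,
which acts on $A_i$ as the scalar $i$. A form $\theta$ has {\em weight}
$w$ if $t^*\theta=t^w\theta$ for all $t\in\C^*$.

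The group $\C^*$ permutes the finitely many irreducible Poisson
subvarieties $S$ of $X$, so it preserves each of them. Hence $S$ is again
a graded Poisson variety with finitely many leaves, with the same $l$. Let
$\dim S=2m$, let $\omega_S$ be the symplectic form of $S^{\reg}$, and put
$\Omega_S=\omega_S^{m}$; if $S$ is a point, $\Omega_S=1$. By
\eqref{eq:graded} the form $\omega_S$ has weight $l$. Therefore the Lie
derivatives of $\Omega_S$ are
\begin{align}\label{eq:Lie}
L_\eu\Omega_S=ml\,\Omega_S,\quad L_{\xi_a}\Omega_S=0\quad(a\in\C[X]).
\end{align}
The complement of $S^{\reg}$ in $\bar S$ has codimension at least two.
Consequently $\Omega_S$ trivializes the canonical sheaf of $\bar S$, and
$\omega_S$ extends to a symplectic form on $\bar S^{\reg}$. The ring
$\C[\bar S]$ is non-negatively graded, since it is a domain integral over
$\C[S]$.

\section{Log discrepancies and log canonical modifications}\label{sec:lc}

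We follow the terminology of \cite{KM,Kol}, and write lc for log
canonical.

Let $K$ be a finitely generated field over $\C$. A {\em $j$-canonical
form} on $K$ is a nonzero element $\theta$ of the $j$-th tensor power of
$\det\Omega^1_{K/\C}$. A {\em divisorial valuation} is a valuation
$v=c\ord_P$, where $c\in\Q_{>0}$ and $P$ is a prime divisor on a normal
model of $K$. Set
\begin{align*}
A_\theta(v)=c\Bigl(1+\frac{\ord_P\theta}{j}\Bigr).
\end{align*}
Then $A_{h\theta}(v)=A_\theta(v)+v(h)/j$ for $h\in K^\times$. We use the
following standard facts.

\begin{enumerate}
\item[(D1)] The restriction of a divisorial valuation to a subfield
containing $\C$ is trivial or divisorial. This follows from Abhyankar's
inequality and Zariski's characterization of divisorial valuations by
their residue fields \cite[Lemma 2.45]{KM}.
\item[(D2)] If $K'/K$ is finite, a divisorial valuation $v$ of $K$ extends
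to a divisorial valuation $v'$ of $K'$, and $A_\theta(v')=A_\theta(v)$.
This is the Hurwitz formula.
\item[(D3)] If $(Y,D)$ is an lc pair and $\theta\in H^0(Y,j(K_Y+D))$, then
$A_\theta(v)\geq0$ for every $v$ with a center on $Y$.
\item[(D4)] If $Y$ is normal and $\Omega$ trivializes its canonical sheaf,
then $Y$ is lc (resp.\ canonical) if and only if $A_\Omega(\ord_P)\geq0$
(resp.\ $\geq1$) for all prime divisors $P$ over $Y$. It suffices to check
the exceptional divisors of one log resolution.
\end{enumerate}

\begin{Lem}\label{Lem:product}
Let $\Omega$ be a $1$-canonical form on $K$, $(F,D_F)$ an irreducible
projective lc pair over $\C$, and $0\ne\eta\in H^0(F,j(K_F+D_F))$.
Consider the $j$-canonical form $\theta=\Omega^j\otimes\eta$ on the
function field of $F\times\Spec K$. If $v$ is a divisorial valuation of
this field which is nontrivial on $K$, then
\begin{align*}
A_\theta(v)\geq A_\Omega(v|_K).
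\end{align*}
\end{Lem}
\begin{proof}
By (D1), $v|_K$ is a multiple of $\ord_Q$ for a prime divisor $Q$ on a
model $U$ of $K$. Shrinking $U$, we may assume that $U$ and $Q$ are
smooth, that $Q$ has an equation $q$, and that $\Omega=q^a\sigma$ with
$a\in\Z$ and $\sigma$ a generator of $\mc{O}_U(K_U+Q)$. Then
$A_\Omega(v|_K)=a\,v(q)$.

Since $F$ is proper, $v$ has a center on $U\times F$. The pair
$(U\times F,\,Q\times F+U\times D_F)$ is lc, as one sees from the product
of $U$ with a log resolution of $(F,D_F)$. Hence
$A_{\sigma^j\otimes\eta}(v)\geq0$ by (D3). As
$\theta=q^{aj}\sigma^j\otimes\eta$, we get $A_\theta(v)\geq a\,v(q)$.
\end{proof}

\begin{Th}[{\cite[Theorem 1.1]{OX}}]\label{Th:OX}
Let $Z$ be a normal variety with $K_Z$ $\Q$-Cartier. There is a projective
birational morphism $f:Y\ra Z$, with $Y$ normal, such that $(Y,E)$ is lc
and $K_Y+E$ is $f$-ample, where $E$ is the sum of all the $f$-exceptional
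prime divisors.
\end{Th}

The pair $(Y,E)$ is the {\em lc modification} of $Z$. If $E=0$ then
$K_Y=f^*K_Z$, so $Z$ itself is lc.

For the rest of this section $X$ is an irreducible graded Poisson variety
of dimension $2n$ with finitely many leaves. Let $\tilde X\ra\bar X$ be
the functorial log resolution and $\tilde E$ its reduced exceptional
divisor. The action of $\C^*$ lifts to $\tilde X$. Every derivation of
$\C[X]$ extends to $\C[\bar X]$ \cite{Sei} and lifts to a vector field on
$\tilde X$ tangent to each component of $\tilde E$. For the last
statement, and for local flows on singular spaces, see \cite[\S4]{GKK}.

Since $K_{\bar X}$ is trivial, $\bar X$ has an lc modification
$f:Y\ra\bar X$. The divisor $K_Y+E$ is ample, because $\bar X$ is affine.
Put
\begin{align*}
B_j=H^0(Y,j(K_Y+E)).
\end{align*}

\begin{Lem}\label{Lem:lift}
\begin{enumerate}
\item The action of $\C^*$ and the vector fields $\xi_a$, $a\in\C[X]$,
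lift to $Y$ and preserve each component of $E$.
\item All the weights of $\C^*$ on $B_j$ are at least $jnl$.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) By (D3), a $j$-canonical form $\theta$ belongs to $B_j$ if and only if
it is regular on $\bar X^{\reg}$ and $A_\theta(v)\geq0$ for all $v$ with a
center on $\bar X$. The same description holds for
$H^0(\tilde X,j(K_{\tilde X}+\tilde E))$, so the two spaces coincide.
Hence $B_j$ is a rational representation of $\C^*$, and it is stable under
$L_{\xi_a}$. Thus $\C^*$ acts by automorphisms, and $L_{\xi_a}$ by a
derivation of degree zero, on the graded ring $\bigoplus_jB_j$. Both
therefore act on $Y=\Proj\bigoplus_jB_j$. The action of $\C^*$ and the
local flows of $\xi_a$ commute with $f$. So they preserve the exceptional
locus of $f$ and, by continuity, each of its components.

(2) We have $B_j\subset\C[\bar X]\,\Omega_X^j$. The ring $\C[\bar X]$ is
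non-negatively graded and $\Omega_X$ has weight $nl$.
\end{proof}

\section{Exceptional divisors over symplectic leaves}\label{sec:proof}

We keep the notation $X$, $\tilde X$, $(Y,E)$ of the previous section.

Suppose that $E\neq0$, and let $G$ be the normalization of a component of
$E$. By adjunction \cite[\S4.1]{Kol} there is an effective $\Q$-divisor
$D$ on $G$, the different, such that $(G,D)$ is lc and the residue map
gives an isomorphism
\begin{align}\label{eq:adj}
\mc{O}_Y(j(K_Y+E))|_G\cong\mc{O}_G(j(K_G+D))
\end{align}
for all sufficiently divisible $j$. The divisor $D$ is determined by
\eqref{eq:adj}. Hence it is preserved by local analytic isomorphisms of
$(Y,E)$ that preserve the chosen component. By Lemma \ref{Lem:lift} the
action of $\C^*$ and the local flows of the $\xi_a$ lift to $(G,D)$, and
\eqref{eq:adj} is $\C^*$-equivariant.

Let $S$ be the image of $G$ in $X$. If $h\in\C[X]$ vanishes on $G$, so
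does $\xi_a(h)$. Thus $S$ is an irreducible Poisson subvariety, and
\begin{align*}
\dim S=2m<2n.
\end{align*}
Let $G\overset{g}{\ra}S'\ra S$ be the Stein factorization, and put
$K=\C(S')$. Choose a dense open subset $U\subset S'$ which is \'etale over
$S^{\reg}$, over which $G$ and the components of $D$ are flat, and over
which the fibers $(G_u,D_u)$ of $g$ are irreducible projective lc pairs
with $K_{G_u}+D_u=(K_G+D)|_{G_u}$. This divisor is ample by
\eqref{eq:adj}. Fix one of these fibers and call it $(F,D_F)$.

\begin{Lem}\label{Lem:isotrivial}
\begin{enumerate}
\item $(G_u,D_u)\cong(F,D_F)$ for all $u\in U$.
\item Over a finite Galois extension $K'$ of $K$, the generic fiber of
$g:(G,D)\ra S'$ becomes isomorphic to $(F,D_F)\times\Spec K'$.
\item The group $\Gamma=\Aut(F,D_F)$ is finite.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) The vector fields $\xi_a$ span the tangent spaces of $S^{\reg}$, and
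hence those of $U$. So a point $u\in U$ is carried to any nearby point by
a composition of their flows for small times. Since $g$ is proper, these
flows are defined on a neighborhood of $G_u$. They give analytic
isomorphisms between nearby fibers of $(G,D)$, which are algebraic because
the fibers are projective. As $U$ is connected, (1) follows.

(2) The isomorphisms from $(F,D_F)$ to the fibers over $U$ are
parametrized, through their graphs in the relative Hilbert scheme, by a
countable union of schemes of finite type over $U$. Their images cover
$U(\C)$ by (1). Since $\C$ is uncountable, one of them dominates $U$. A
closed point of its generic fiber gives the isomorphism over a finite
extension of $K$, which we may enlarge to a Galois extension.

(3) As $(F,D_F)$ is lc and $K_F+D_F$ is ample, the smooth variety
$F^{\reg}\setminus\Supp D_F$ is of log general type. Its automorphism
group contains $\Gamma$, and is finite by \cite[Theorem 11.12]{Iit}.
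\end{proof}

\begin{Pro}\label{Pro:form}
Suppose that $\bar S$ has canonical singularities. Then for every
sufficiently divisible $j>0$ the space $H^0(G,j(K_G+D))$ contains a
nonzero element of weight $jml$.
\end{Pro}
\begin{proof}
For sufficiently divisible $j$ there is a nonzero $\Gamma$-invariant
element $\eta$ of $H^0(F,j(K_F+D_F))$: take the product of the
$\Gamma$-translates of a nonzero section. We transport $\eta$ to the
generic fiber of $g$ over $K'$ by Lemma \ref{Lem:isotrivial} (2). Two
choices of the isomorphism differ by an element of $\Gamma$. So the result
is independent of the choice, and it descends to a relative $j$-canonical
form $\eta_K$ on the generic fiber over $K$.

The restriction of $\eta_K$ to a general fiber $G_u$ is the image of
$\eta$ under an arbitrary isomorphism $(F,D_F)\cong(G_u,D_u)$. Since
$t\in\C^*$ maps $(G_u,D_u)$ isomorphically onto $(G_{tu},D_{tu})$, the
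form $\eta_K$ is $\C^*$-invariant. Hence
\begin{align*}
\theta=\Omega_S^{\,j}\otimes\eta_K
\end{align*}
is a $j$-canonical form on $\C(G)$ of weight $jml$.

It remains to show that $\ord_P\theta\geq-j\,d_P$ for each prime divisor
$P$ of $G$, where $d_P\geq0$ is the coefficient of $P$ in $D$. If $P$
dominates $S$, this can be checked on the generic fiber, where it holds by
the choice of $\eta$.

Suppose that $P$ does not dominate $S$. Then the restriction $w$ of
$v=\ord_P$ to $\C(S)$ is nontrivial, takes integer values, and has a
center on $\bar S$. By (D1), $w=c\ord_Q$ for a prime divisor $Q$ over
$\bar S$ and an integer $c\geq1$. Since $\bar S$ is canonical, (D4) gives
$A_{\Omega_S}(w)\geq1$. Extend $v$ to a valuation $v'$ of the function
field of $F\times\Spec K'$, which is a finite extension of $\C(G)$. By
(D2) and Lemma \ref{Lem:product},
\begin{align*}
A_\theta(v)=A_\theta(v')\geq A_{\Omega_S}(v'|_{K'})=A_{\Omega_S}(w)\geq1.
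\end{align*}
This says that $\ord_P\theta\geq0$.
\end{proof}

\begin{Pro}\label{Pro:lc}
Suppose that $\bar S$ has canonical singularities for every irreducible
Poisson subvariety $S\subsetneq X$. Then $\bar X$ is lc.
\end{Pro}
\begin{proof}
If not, then $E\ne0$. Let $G$, $D$ and $S$ be as above. Choose $j$ such
that $j(K_Y+E)$ is Cartier and \eqref{eq:adj} and Proposition
\ref{Pro:form} hold. Consider the graded module
\begin{align*}
M=\bigoplus_{k\geq0}H^0(G,kj(K_G+D))
\quad\text{over the ring}\quad B=\bigoplus_{k\geq0}B_{kj}.
\end{align*}
The variety $Y$ is projective over an affine variety, $j(K_Y+E)$ is ample,
and $G\ra Y$ is finite. So $M$ is a finitely generated $B$-module by
\eqref{eq:adj}. The module structure is $\C^*$-equivariant, and we may
choose generators which are homogeneous both for $k$ and for the weight.

For an element of $B$ or $M$ of degree $k$ and weight $w$, consider the
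number $w-kjnl$. It is additive under multiplication, and it is
non-negative on $B$ by Lemma \ref{Lem:lift} (2). Hence it is bounded from
below on $M$. But let $\theta$ be the element given by Proposition
\ref{Pro:form}. Its power $\theta^k\in M$ is nonzero, and for it this
number is $kjl(m-n)$, which tends to $-\infty$. This is a contradiction.
\end{proof}

\begin{Pro}\label{Pro:canonical}
If $\bar X$ is lc, then it has canonical singularities.
\end{Pro}
\begin{proof}
The divisor of $\Omega_X$ on $\tilde X$ is supported on the simple normal
crossing divisor $\tilde E$. By (D4) its poles are at most simple, and we
have to show that there are none. Suppose otherwise. Choose a maximal set
of polar components with nonempty intersection, and let $T$ be a connected
component of this intersection. Then $T$ is smooth, it meets no other
polar component, and it lies in no other component of $\tilde E$. So the
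iterated residue $\rho$ of $\Omega_X$ is a nonzero regular form of top
degree on $T$.

The vector fields $\eu$ and $\xi_a$ are tangent to the components of
$\tilde E$. Hence they are tangent to $T$, and their Lie derivatives
commute with the residue. In particular the image $S$ of $T$ in $X$ is an
irreducible Poisson subvariety, of dimension $2m<2n$. Over a dense open
subset of $S^{\reg}$ the projective morphism $T\ra S$ is smooth, and we
can write $\rho=\Omega_S\otimes\eta$ with $\eta$ a regular relative form
of top degree. Choose a point $s$ in this open subset such that the
restriction $\eta_s$ of $\eta$ to the fiber $T_s$ is not identically zero.

The vector $\eu(s)$ is tangent to the leaf $S^{\reg}$. So there is
$a\in\C[X]$ such that
\begin{align*}
\delta=\eu-\xi_a
\end{align*}
vanishes at $s$. Then $\delta$ is tangent to $T_s$. By \eqref{eq:Lie} we
have $L_\delta\rho=nl\,\rho$ and $L_\delta\Omega_S=ml\,\Omega_S$.
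Therefore
\begin{align*}
L_\delta\eta_s=(n-m)l\,\eta_s\neq0.
\end{align*}
On the other hand $L_\delta\eta_s=d(\iota_\delta\eta_s)$ by Cartan's
formula. This is zero, because every holomorphic form on the smooth
projective variety $T_s$ is closed. We have reached a contradiction.
\end{proof}

\begin{proof}[Proof of the ``only if'' part of Main Theorem]
The irreducible components of $X$ are graded Poisson varieties with
finitely many leaves, so we may assume that $X$ is irreducible. We show by
induction on $\dim X$ that $\bar X$ has canonical singularities. This is
clear for a point. In general the induction hypothesis applies to every
irreducible Poisson subvariety $S\subsetneq X$. So $\bar X$ is lc by
Proposition \ref{Pro:lc}, and canonical by Proposition
\ref{Pro:canonical}.

Canonical singularities are rational \cite[Theorem 5.22]{KM}, hence
Cohen--Macaulay. As $K_{\bar X}$ is trivial, $\bar X$ is Gorenstein. By
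\cite[Theorem 6]{N1}, a variety with rational Gorenstein singularities and
a symplectic form on its smooth locus has symplectic singularities.
\end{proof}

\begin{Rem}\label{Rem:sharp}
Both positivity conditions in \eqref{eq:graded} are needed. The normal
surface $x^k+y^k+z^k=0$, $k\geq2$, with the Jacobian bracket has two
leaves, and the bracket has degree $k-3$. For $k=3$, where $l=0$, the
surface is lc but not canonical. For $k=4$, where $l=-1$, it is not lc. If
we reverse the grading of the quartic, then $l=1$ but there are functions
of negative degree.

The normalization is needed too, even for admissible affine vertex
algebras. In type $G_2$, at an admissible level with denominator $2$, the
associated variety is the closure of the eight-dimensional nilpotent orbit
\cite{A2}, and this is not normal \cite{LS}.
\end{Rem}

\section{Consequences for quasi-lisse vertex algebras}\label{sec:VA}

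\begin{proof}[Proof of Theorem \ref{Th:VA}]
By \S\ref{sec:leaves}, $S$ is a graded Poisson variety with finitely many
leaves, and the leaf in question is $S^{\reg}$. So $\bar S$ has symplectic
singularities by Main Theorem. The degree zero part of $\C[\bar S]$ is a
domain finite over $\C$, hence equal to $\C$. Thus $\C^*$ contracts
$\bar S$ to a point. In (1)--(3) we may assume that $n>0$.

(1) The first assertion was obtained at the end of \S\ref{sec:proof}. The
Hilbert series of the canonical module of a Cohen--Macaulay graded algebra
of dimension $d$ is $(-1)^dH(q^{-1})$ \cite{Sta}. Here $d=2n$, and the
canonical module is freely generated by $\Omega_S$, which has weight $n$
for the grading induced from $V$.

(2) By Braun's theorem \cite{Bra}, the smooth locus of a small
neighborhood of a Kawamata log terminal singularity has a finite
fundamental group. We apply this at the vertex of $\bar S$. The
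contracting action shows that $\pi_1(\bar S^{\reg})$ is finite. The leaf
is obtained from the manifold $\bar S^{\reg}$ by removing a closed
subvariety of codimension at least two, so it has the same fundamental
group.

(3) Multiply all weights by $r$, so that $l=r$. Then $\C[S]$ is generated
in positive integral degrees at most $rN$. Let $e$ be the least common
multiple of the positive integers not exceeding $rN$. Each generator has a
power of degree $e$. Taking $2n$ general linear combinations of these
powers, we obtain a polynomial subring over which $\C[S]$, and hence
$\C[\bar S]$, is finite. By (1), $\C[\bar S]$ is free over this subring,
and its Hilbert series is a rational function of degree $-nl$. So a
homogeneous basis lies in degrees at most $2ne-nl$. It follows that
$\C[\bar S]$ is generated in degrees at most $2ne$. By Namikawa's
finiteness theorem \cite{N3}, there are only finitely many conical
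symplectic varieties of a given dimension whose coordinate rings are
generated in degrees below a given bound.

(4) Let $A(V)$ be Zhu's algebra of $V$. There is a surjective homomorphism
of graded Poisson algebras $R_V\ra\gr A(V)$ \cite[Proposition 3.3]{ALY},
and $\gr I$ is a graded Poisson ideal of $\gr A(V)$. Hence the zero set of
$\gr I$ is a graded Poisson subvariety of $X_V$, and Main Theorem applies
to it.
\end{proof}

For instance, the normalization of a two-dimensional component of $X_V$ is
always a Kleinian singularity $\C^2/\Gamma$ with $\Gamma\subset SL_2(\C)$
finite. Assertion (4) applies to the annihilator of the top component of
any positively graded $V$-module.

\appendix

\section{Filtered Poisson algebras}

Let $A$ be a Poisson algebra with an exhaustive filtration
$0=A_{\leq-1}\subset A_{\leq0}\subset\cdots$ such that $1\in A_{\leq0}$ and
\begin{align*}
A_{\leq i}A_{\leq j}\subset A_{\leq i+j},\quad
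\{A_{\leq i},A_{\leq j}\}\subset A_{\leq i+j-l}
\end{align*}
for some $l>0$. Then $\gr A$ has a Poisson bracket of degree $-l$. We do
not assume that $\gr A$ is reduced or normal.

\begin{Th}\label{Th:filtered}
Suppose that $\gr A$ is finitely generated and that $\Spec(\gr A)_{\red}$
has finitely many leaves. Then $\Spec A_{\red}$ has finitely many leaves,
and the normalization of the closure of each leaf has symplectic
singularities.
\end{Th}
\begin{proof}
The hypotheses pass to the quotient of $A$ by a prime Poisson ideal. By
Lemma \ref{Lem:leaves} it is therefore enough to assume that $A$ is a
domain, and to show that the normalization $\bar X$ of $X=\Spec A$ has
symplectic singularities. Let $d=\dim X$, which we may take to be
positive.

Let $\mc{X}=\Spec\bigoplus_iA_{\leq i}\hbar^i$, with the bracket
$\{a\hbar^i,b\hbar^j\}=\{a,b\}\hbar^{i+j-l}$. This is a graded Poisson
variety on which $\hbar$ is Poisson central. The fiber
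$\mc{X}_0=\Spec\gr A$ of $\hbar$ has pure dimension $d$, and its
complement is $X\times\C^*$. By Lemma \ref{Lem:leaves}, the smooth locus
$U$ of $(\mc{X}_0)_{\red}$ is symplectic, and its complement has dimension
at most $d-2$.

By the splitting theorem \cite[Proposition 3.3]{Ka1}, the completion of
$\mc{X}$ at a point of $U$ is the product of a symplectic formal disc of
dimension $d$ and a reduced formal curve. Being central, $\hbar$ is a
function on the curve. Its orders on the normalized branches of the curve
are among the multiplicities of the divisor of $\hbar$ on $\bar{\mc{X}}$.
Let $e$ be a common multiple of these multiplicities, and let $\mc{Y}$ be
the normalization of the variety obtained from $\mc{X}$ by adjoining
$t=\hbar^{1/e}$. After multiplying degrees by $e$, it is a graded Poisson
variety. The local description shows that $t:\mc{Y}\ra\C$ is smooth with
symplectic fibers along the preimage of $U$. In particular the divisor
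$\mc{Y}_0=\{t=0\}$ is reduced.

Let $\mc{Z}\subset\mc{Y}$ be the locus where $t$ is not smooth or the
bracket on the fiber is degenerate. It is closed and $\C^*$-stable, and
$\dim(\mc{Z}\cap\mc{Y}_0)\leq d-2$. Since the grading is non-negative and
$t$ has positive degree, every nonempty closed $\C^*$-stable subset of
$\mc{Y}$ meets $\mc{Y}_0$. Hence $\dim\mc{Z}\leq d-1$, that is, $\mc{Z}$
has codimension at least two. So the product of $dt$ with the symplectic
volume form of the fibers trivializes $K_{\mc{Y}}$.

The normalization of $\mc{Y}_0$ is finite over $(\mc{X}_0)_{\red}$. By
Lemma \ref{Lem:finite} and Main Theorem it has canonical singularities.
The different on it is zero, because $\mc{Z}\cap\mc{Y}_0$ has codimension
at least two in $\mc{Y}_0$. By inversion of adjunction
\cite[Theorem 4.9]{Kol}, the pair $(\mc{Y},\mc{Y}_0)$ is purely log
terminal near $\mc{Y}_0$. The locus where this property fails is closed
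and $\C^*$-stable, so it is empty. Thus
$\mc{Y}\setminus\mc{Y}_0\cong\bar X\times\C^*$ is Kawamata log terminal.
It follows that $\bar X$ is Kawamata log terminal, and symplectic outside
a subset of codimension at least two. It therefore has rational Gorenstein
singularities, and we conclude by \cite[Theorem 6]{N1}.
\end{proof}

For $V$ as in Introduction, let $\mc{N}_V\subset X_V$ be the common zero
set of the homogeneous Poisson central functions of positive degree. For
the universal affine vertex algebra of $\fing$ this is the nilpotent cone.

\begin{Co}
Suppose that $\mc{N}_V$ has finitely many symplectic leaves. Then every
symplectic leaf of $X_V$ is locally closed, and the normalization of its
closure has symplectic singularities.
\end{Co}
\begin{proof}
Let $x\in X_V$, and let $A$ be the quotient of $\C[X_V]$ by the ideal
generated by the elements $z-z(x)$ with $z$ Poisson central. We filter $A$
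by degree. The leaf through $x$ is a leaf of $\Spec A_{\red}$, and
$\Spec(\gr A)_{\red}$ is a Poisson subvariety of $\mc{N}_V$. Now apply
Theorem \ref{Th:filtered} and Lemma \ref{Lem:leaves}.
\end{proof}

\begin{thebibliography}{GKK}

\bibitem[A1]{A1} T.~Arakawa.
A remark on the $C_2$-cofiniteness condition on vertex algebras.
{\em Math. Z.}, 270:559--575, 2012.

\bibitem[A2]{A2} T.~Arakawa.
Associated varieties of modules over Kac--Moody algebras and
$C_2$-cofiniteness of $W$-algebras.
{\em Int. Math. Res. Not.}, 2015(22):11605--11666, 2015.

\bibitem[A3]{A3} T.~Arakawa.
Rationality of admissible affine vertex algebras in the category $\mc{O}$.
{\em Duke Math. J.}, 165:67--93, 2016.

\bibitem[A4]{A4} T.~Arakawa.
Rationality of $W$-algebras: principal nilpotent cases.
{\em Ann. of Math. (2)}, 182:565--604, 2015.

\bibitem[A5]{A5} T.~Arakawa.
Associated varieties and Higgs branches (a survey). arXiv:1712.01945.

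\bibitem[ADS]{ADS} D.~Adamovi\'c, X.~Dai, and K.~Sun.
Classification of quasi-lisse simple affine vertex algebras.
arXiv:2611.12723.

\bibitem[AK]{AK} T.~Arakawa and K.~Kawasetsu.
Quasi-lisse vertex algebras and modular linear differential equations.
arXiv:1610.05865.

\bibitem[ALY]{ALY} T.~Arakawa, C.~H.~Lam, and H.~Yamada.
Zhu's algebra, $C_2$-algebra and $C_2$-cofiniteness of parafermion vertex
operator algebras. {\em Adv. Math.}, 264:261--295, 2014.

\bibitem[AM]{AM} T.~Arakawa and A.~Moreau.
On the irreducibility of associated varieties of W-algebras.
arXiv:1608.03142.

\bibitem[Bea]{Bea} A.~Beauville.
Symplectic singularities. {\em Invent. Math.}, 139:541--549, 2000.

\bibitem[Bel]{Bel} G.~Bellamy.
Coulomb branches have symplectic singularities.
{\em Lett. Math. Phys.}, 113, 2023.

\bibitem[BG]{BG} K.~A.~Brown and I.~Gordon.
Poisson orders, symplectic reflection algebras and representation theory.
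{\em J. Reine Angew. Math.}, 559:193--216, 2003.

\bibitem[BH]{BH} A.~Broustet and A.~H\"oring.
Singularities of varieties admitting an endomorphism.
{\em Math. Ann.}, 360:439--456, 2014.

\bibitem[BR]{BR} C.~Beem and L.~Rastelli.
Vertex operator algebras, Higgs branches, and modular differential
equations. {\em J. High Energy Phys.}, 2018(8):114, 2018.

\bibitem[Bra]{Bra} L.~Braun.
The local fundamental group of a Kawamata log terminal singularity is
finite. {\em Invent. Math.}, 226:845--896, 2021.

\bibitem[BS]{BS} G.~Bellamy and T.~Schedler.
Symplectic resolutions of quiver varieties.
{\em Selecta Math. (N.S.)}, 27, 2021.

\bibitem[Fl1]{Fl1} H.~Flenner.
Rationale quasihomogene Singularit\"aten.
{\em Arch. Math.}, 36:35--44, 1981.

\bibitem[Fl2]{Fl2} H.~Flenner.
Extendability of differential forms on non-isolated singularities.
{\em Invent. Math.}, 94:317--326, 1988.

\bibitem[GKK]{GKK} D.~Greb, S.~Kebekus, and S.~J.~Kov\'acs.
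Extension theorems for differential forms and Bogomolov--Sommese vanishing
on log canonical varieties. {\em Compos. Math.}, 146:193--219, 2010.

\bibitem[Hin]{Hin} V.~Hinich.
On the singularities of nilpotent orbits.
{\em Israel J. Math.}, 73:297--308, 1991.

\bibitem[HSS]{HSS} H.-C.~Herbig, G.~W.~Schwarz, and C.~Seaton.
Symplectic quotients have symplectic singularities.
{\em Compos. Math.}, 156:613--646, 2020.

\bibitem[Iit]{Iit} S.~Iitaka.
{\em Algebraic geometry}. Graduate Texts in Mathematics 76, Springer,
1982.

\bibitem[Ka1]{Ka1} D.~Kaledin.
Symplectic singularities from the Poisson point of view.
{\em J. Reine Angew. Math.}, 600:135--156, 2006.

\bibitem[Ka2]{Ka2} D.~Kaledin.
Normalization of a Poisson algebra is Poisson.
{\em Proc. Steklov Inst. Math.}, 264:70--73, 2009.

\bibitem[KM]{KM} J.~Koll\'ar and S.~Mori.
{\em Birational geometry of algebraic varieties}.
Cambridge Tracts in Mathematics 134, 1998.

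\bibitem[Kol]{Kol} J.~Koll\'ar.
{\em Singularities of the minimal model program}.
Cambridge Tracts in Mathematics 200, 2013.

\bibitem[Li]{Li} Hao Li.
Quasi-lisse vertex (super)algebras. arXiv:2308.04993.

\bibitem[LS]{LS} T.~Levasseur and S.~P.~Smith.
Primitive ideals and nilpotent orbits in type $G_2$.
{\em J. Algebra}, 114:81--105, 1988.

\bibitem[N1]{N1} Y.~Namikawa.
Extension of $2$-forms and symplectic varieties.
{\em J. Reine Angew. Math.}, 539:123--147, 2001.

\bibitem[N2]{N2} Y.~Namikawa.
Equivalence of symplectic singularities.
{\em Kyoto J. Math.}, 53:483--514, 2013.

\bibitem[N3]{N3} Y.~Namikawa.
A finiteness theorem on symplectic singularities.
{\em Compos. Math.}, 152:1225--1236, 2016.

\bibitem[NO]{NO} Y.~Namikawa and Y.~Odaka.
Canonical torus action on symplectic singularities. arXiv:2503.15791.

\bibitem[OX]{OX} Y.~Odaka and C.~Xu.
Log-canonical models of singular pairs and its applications.
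{\em Math. Res. Lett.}, 19:325--334, 2012.

\bibitem[Pan]{Pan} D.~I.~Panyushev.
Rationality of singularities and the Gorenstein property for nilpotent
orbits. {\em Funct. Anal. Appl.}, 25:225--226, 1991.

\bibitem[Sei]{Sei} A.~Seidenberg.
Derivations and integral closure.
{\em Pacific J. Math.}, 16:167--173, 1966.

\bibitem[Sta]{Sta} R.~P.~Stanley.
Hilbert functions of graded algebras. {\em Adv. Math.}, 28:57--83, 1978.

\bibitem[Wat]{Wat} K.~Watanabe.
Rational singularities with $k^*$-action. In {\em Commutative algebra
(Trento, 1981)}, pages 339--351. Dekker, 1983.

\bibitem[XZG]{XZG} C.~Xu, Z.~Zhuang, and H.~Guenancia.
Stable degeneration, non-degenerate forms, and Kaledin's conjecture.
arXiv:2606.02401.

\bibitem[Zhu]{Zhu} Y.~Zhu.
Modular invariance of characters of vertex operator algebras.
{\em J. Amer. Math. Soc.}, 9:237--302, 1996.

\end{thebibliography}

\end{document}
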